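# Berkovich spaces are locally contractible

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every Berkovich analytic space is locally contractible, and that every compact one has the homotopy type of a finite simplicial complex. No hypothesis is made on the ground field or on the singularities. We also extend the Hrushovski–Loeser retraction theorem to all strictly affinoid spaces, and we study the topology of images of analytic morphisms.

## 0. Introduction

Let $k$ be a complete non-archimedean field. Analytic spaces are those of [B93], and compact spaces are Hausdorff. A *polyhedron* is a space homeomorphic to a finite simplicial complex. A space is *locally contractible* if every neighbourhood $U$ of a point contains a neighbourhood whose inclusion in $U$ is null-homotopic.

**Known results.** Berkovich treated curves [B90]. He then proved local contractibility for spaces locally embeddable in smooth ones, and retracted generic fibres of polystable formal schemes onto polyhedra [B99]. Hrushovski and Loeser [HL] proved that semi-algebraic subsets of analytifications of quasi-projective varieties retract onto polyhedra and have bases of contractible open sets.

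Beyond curves, these theorems require smoothness, a special model, or algebraicity. For arbitrary compact spaces, Poineau [P] proved finiteness for the variation of $\pi_0\{|f|\ge r\}$. Ducros and Thuillier [DT] present their theory of skeleta as a first step towards the homotopy type of general Berkovich spaces. Ducros [D] decomposes the image of a morphism of compact spaces into cells, but does not address its homotopy type.

**New results.**

**Theorem A.** *Let $k$ be arbitrary, possibly trivially valued.*

1. *Every $k$-analytic space is locally contractible.*
2. *Every compact $k$-analytic space $X$ has the homotopy type of a polyhedron. Given $f_1,\dots,f_m\in\mathcal O(X)$, so does each set $\{r_i\le|f_i|\le s_i \text{ for all } i\}$, and these sets have finitely many homotopy types.*
3. *If $k$ is nontrivially valued, every good strictly $k$-analytic space has a basis of contractible open sets.*

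For a list $f=(f_1,\dots,f_m)$ of functions, write $|f|=(|f_1|,\dots,|f_m|)$. From now on, "semialgebraic" refers to real semialgebraic geometry.

**Theorem B.** *Let $k$ be nontrivially valued, $X$ strictly $k$-affinoid, and $f$ a finite list in $\mathcal O(X)$. After adding finitely many functions to $f$, there is a homotopy $H_t\colon X\to X$ such that, with $\rho=H_1$ and $\Upsilon=\rho(X)$:*

- **(R1)** *$H_0=\mathrm{id}$ and $H_t\rho=\rho H_t=\rho$ for all $t$;*
- **(R2)** *$|f|\circ H_t=|f|$ for all $t$;*
- **(R3)** *$\Upsilon$ can be identified with a compact semialgebraic set of dimension $\le\dim X$, on which $|f|$ is semialgebraic and finite-to-one;*
- **(R4)** *$|u(x)|\le|u(\rho x)|$ for all $x\in X$ and $u\in\mathcal O(X)$.*

**Theorem C.** *If $k$ is nontrivially valued, every compact separated strictly $k$-analytic space $X$ has a polyhedron of dimension $\le \dim X$ as a deformation retract.*

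**Theorem D.** *Suppose that $k$ has a countable dense subset, as $\mathbf C_p$ and $\mathbf F_p((t))$ do. The image of any morphism of compact $k$-analytic spaces is a compact metrizable absolute neighbourhood retract (ANR). In particular it is locally contractible and has the homotopy type of a polyhedron.*

We do not claim A(3) for non-good or non-strict spaces, nor that the homotopy in Theorem C fixes the polyhedron at all times.

**Method.** From [HL] we borrow the strategy of fibring by curves and controlling "forward branching". Two new ingredients make it work for analytic spaces. First, all forward branching can be captured by a *monic* polynomial (Proposition 2.3). The fibrewise retraction is then continuous over the whole base, with no blow-up. Second, every compact strictly analytic space carries a polydisc bundle whose total space is affinoid (Proposition 4.1). Theorem D combines Theorem B with the main geometric results of [D].

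A *geometric point* takes values in a complete algebraically closed extension $L$ of $k$ with $|L^\times|=\mathbf R_{>0}$. In §§2–3, $k$ is nontrivially valued, $A_n=k\{T_1,\dots,T_n\}$ and $\mathbf D^n=\mathcal M(A_n)$. We use [BGR] for standard affinoid algebra.

## 1. Finite quotients

Let a finite group $G$ act on a compact space $X$. Let $\pi\colon X\to S=X/G$ be the quotient map, and put $N_\pi(s)=\#\pi^{-1}(s)$.

The points over $s$ have arbitrarily small disjoint open neighbourhoods $U_i$ that are permuted transitively by $G$. With $U=\pi(U_i)$ we have $\pi^{-1}(U)=\coprod U_i$, and:

$(*)$ If $s'\in U$ and $N_\pi(s')\le N_\pi(s)$, then each $U_i$ contains exactly one point over $s'$.

Call a path $\gamma$ in $S$ *admissible* if, for every $t$, we have $N_\pi(\gamma(t'))\le N_\pi(\gamma(t))$ for all $t'>t$ close enough to $t$.

**Lemma 1.1.** *An admissible path has a unique lift with a given initial point. A homotopy $H$ of $S$ with $H_0=\mathrm{id}$ and admissible tracks lifts uniquely to a homotopy $\tilde H$ of $X$ with $\tilde H_0=\mathrm{id}$. The lift is $G$-equivariant. If $H$ satisfies (R1), so does $\tilde H$, and its final image is $\pi^{-1}(H_1S)$.*

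*Proof.* By $(*)$, a lift on $[0,t]$ extends uniquely to a slightly larger interval. The extension is continuous because its graph is closed. A lift on $[0,t)$ has a limit at $t$, because its tails are connected and so eventually lie in a single $U_i$. This proves the first assertion and defines $\tilde H$.

Fix $z\in X$, and call $t$ *good* if $\tilde H_t$ is continuous at $z$. Suppose that all $t<t_0$ are good. Take the $U_i$ for $s=H_{t_0}(\pi z)$. Choose a neighbourhood $O$ of $z$ and an interval $I$ around $t_0$ with $H(\pi O\times I)\subset U$. For $z'\in O$, the set $\tilde H(\{z'\}\times I)$ lies in one $U_i$. Since $I$ contains a good time, we can shrink $O$ so that $i$ is independent of $z'$. As the $U_i$ are arbitrarily small, $\tilde H$ is continuous at $(z,t_0)$.

For $t>t_0$ close to $t_0$, any cluster point of $\tilde H_t(z')$ as $z'\to z$ lies over $H_t(\pi z)$ and outside the other $U_j$. By $(*)$ it equals $\tilde H_t(z)$, so $t$ is good. Hence all times are good and $\tilde H$ is continuous.

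Equivariance follows from uniqueness. The last assertion holds because paths in finite fibres are constant. ∎

We use triangulation and Hardt triviality. We also use that the quotient of a compact semialgebraic set by a closed semialgebraic equivalence relation is semialgebraic [vdD, Ch. 8–10].

**Lemma 1.2.**

1. *A continuous map $P\to P'$ between semialgebraic sets is semialgebraic if its graph lies in a semialgebraic set with finite fibres over $P$.*
2. *If $S$ and $N_\pi$ are semialgebraic, then $X$ has a semialgebraic structure for which $\pi$ is semialgebraic.*

*Proof.* (1) Partition $P$ into finitely many connected semialgebraic sets over which the given set is a disjoint union of continuous semialgebraic graphs. On each piece the map is one of these.

(2) Triangulate $S$ so that $N_\pi$ is constant on open simplices. By $(*)$, $\pi$ is a covering over each open simplex $\sigma$, hence a trivial one. Every point of $\bar\sigma$ has small neighbourhoods with connected trace on $\sigma$. Since the fibres are finite, each section over $\sigma$ therefore extends to $\bar\sigma$. Over an open face, the extension is one of the sheets. These closed sheets make $X$ a finite regular cell complex, and $\pi$ is simplicial after barycentric subdivision. ∎

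## 2. Families of curves

In this section valuations may have any rank. We use quantifier elimination for algebraically closed nontrivially valued fields, in the language with a sort for the value group. It implies that inclusions of such fields are elementary, and that their theory depends only on the characteristic and the residue characteristic.

The following is a form of Krasner's lemma.

**Lemma 2.1.** *Let $M$ be henselian, and let $F,F_1\in M^\circ[Y]$ be monic of the same degree. Suppose all coefficients of $F-F_1$ have absolute value $<|\operatorname{disc}F|^2$. Then $|\operatorname{disc}F_1|=|\operatorname{disc}F|$, and $F$ and $F_1$ have the same number of irreducible factors.*

*Proof.* The first claim is clear. For a root $\alpha$ of $F$, put $\mu_\alpha=|F'(\alpha)|\ge|\operatorname{disc}F|$. By the Newton polygon, $F_1$ has exactly one root in the open ball of radius $\mu_\alpha$ about $\alpha$. These balls are disjoint, since $|\alpha-\alpha'|\ge\mu_\alpha$ for any other root $\alpha'$. We obtain a Galois-equivariant bijection between the two sets of roots. ∎

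Let $L$ be algebraically closed and nontrivially valued. Let $F\in L[T,Y]$ be monic in $Y$, of total degree $\le d$, with $\operatorname{disc}_YF\ne0$. For $c\in L$ and $r\in|L^\times|$, the Gauss valuation is
$$\Big|\sum a_i(T-c)^i\Big|_{c,r}=\max|a_i|r^i .$$
Let $\mathcal V(F,c,r)$ be the set of its extensions to $L[T,Y]/(F)$. The cardinality $N(F,c,r)$ of this set is the number of irreducible factors of $F$ over the henselization of $L(T)$. In rank one we may use the completion instead.

A *jump* of $F$ is a closed ball $D(c,r)$, with $|c|\le1$ and $0<r<1$, such that $N(F,c,\cdot)$ is constant on no interval $[r,r')$ with $r'>r$.

**Lemma 2.2.** *Fix $d$.*

1. *The conditions "$N(F,c,r)=j$" and "$h_1,\dots,h_s$ separate the elements of $\mathcal V(F,c,r)$", for polynomials $h_i$ of bounded degree, are first-order in $c$, $r$ and the coefficients.*
2. *$F$ has at most $d^2+d$ jumps.*

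*Proof.* (1) We first show that polynomials of degree $\le m=3d+3$ separate $\mathcal V(F,c,r)$, by the Riemann–Roch argument of [HL, §7.1].

Valuations on different irreducible components are separated by a factor of $F$. So consider one component, of degree $\delta\le d$, with smooth projective model $C$ of genus $g\le\delta^2$. The group $L(C)^\times$ is generated by functions with at most $g+1$ poles. Indeed, if a function has more, choose a divisor $E$ of $g+1$ of its zeros and a pole $P$. By Riemann–Roch, $E\sim P+E'$ with $E'$ effective. Dividing by the corresponding function lowers the degree.

Let $h$ have at most $g+1$ poles, and let $V\subset L(C)$ be the image of the polynomials of degree $\le m$. Then $\dim V\ge m\delta-\delta^2$. Both $V$ and $hV$ lie in a Riemann–Roch space of dimension at most $m\delta+g+2<2\dim V$. So $h$ is a quotient of elements of $V$, which proves the separation claim.

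By quantifier elimination, the formula
$$\exists y\ \big(F(t,y)=0\ \wedge\ \textstyle\bigwedge_i|h_i(t,y)|=\gamma_i\big)$$
is equivalent to a condition on the $\gamma_i$ and finitely many values $|q(t)|$, where the $q$ are polynomials. Evaluate it at $t=T$ in an algebraic closure of $(L(T),|\cdot|_{c,r})$. Since $|q|_{c,r}$ is definable, so is the set of vectors $(v(h_i))_i$ with $v\in\mathcal V(F,c,r)$. Quantifying over polynomials of degree $\le m$ defines $N$. Comparing cardinalities then defines separation.

(2) By (1) the assertion is first-order, so we may assume $L$ complete with $|L^\times|=\mathbf R_{>0}$. Let $C$ be the smooth projective, possibly disconnected, model of $F=0$. Given $j$ jumps, join the corresponding points of $\mathbf P^{1,\mathrm{an}}$ to the Gauss point of the unit disc.

By semistable reduction, the preimage of this tree in $C^{\mathrm{an}}$ is a finite graph whose first Betti number is at most the sum of the genera, hence at most $d^2$. After subdivision, its edges map homeomorphically to edges ([B90, Ch. 4], [ABBR]).

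Orient edges by increasing radius. Finite morphisms of smooth curves are open, so every vertex has an outgoing edge, except for the at most $d$ vertices over the Gauss point. Over each jump, some vertex has at least two. Therefore
$$j-d\le\#\text{edges}-\#\text{vertices}\le d^2 .\qquad ∎$$

We also need a theorem of Ducros.

**Universal separation** [D12, §2 and Introduction]. *Let $L_0$ be an algebraically closed valued field and $M$ a finite extension of $L_0(T)$. There is a finite subset of $M$ which, for every valued extension $L/L_0$ and every $r\in|L^\times|$, separates the extensions of $|\cdot|_{0,r}$ to $M\otimes_{L_0(T)}L(T)$.*

Let $A=A_{n-1}$. For a homomorphism $b\colon A\to L$, a subscript $b$ denotes specialization of coefficients.

**Proposition 2.3.** *Let $F\in A^\circ[T,Y]$ be monic in $Y$, let $\omega\in A^\circ[T]$ be monic of positive degree, and let $\varpi\in k$ with $0<|\varpi|<1$. Suppose that at all geometric points $b$,*
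$$|c|\le1,\quad\omega_b(c)\neq0\quad\Longrightarrow\quad|\operatorname{disc}_YF_b(c)|>|\varpi\omega_b(c)|.\tag{2.1}$$

*(a) There is a monic multiple $Q\in A[T]$ of $\omega$ such that, at every geometric point $b$, every jump of $F_b$ contains a root of $Q_b$.*

*(b) There are a monic $P\in A[Z]$ and an integer $s$ with the following property. For every geometric point $b$, every root $c$ of $Q_b$ and every $r>0$, the polynomials in $T,Y$ of degree $\le s$ whose coefficients are roots of $P_b$ separate $\mathcal V(F_b,c,r)$.*

*Proof.* Let $\mathcal T$ be the set of sentences, with constants from $A$, that hold at all geometric points. A model of $\mathcal T$ is an algebraically closed valued extension $L/k$ together with a $k$-homomorphism $b\colon A\to L$. It satisfies $b(A^\circ)\subset L^\circ$ and (2.1).

(a) It suffices to show that, in any model, any jump $\beta=D(c,r)$ contains a root of $Q_b$ for *some* monic $Q\in A[T]$. Indeed, the compactness theorem, with extra constants $c$ and $r$, then shows that finitely many $Q$ suffice. We take their product with $\omega$.

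We may assume that $\beta$ contains no root of $\omega_b$. Put
$$\delta=|\varpi\omega_b(c)|=|\varpi\omega_b|_{c,r},\qquad 0<\delta\le|\varpi|.$$
For $t\le\delta^2$, Lemma 2.1 applies to $F_b(c,Y)$ and $F_b(T,Y)$ and gives $N(F_b,c,t)=\deg_YF$. Since $\beta$ is a jump, it follows that $r\ge\delta^2$.

Consider the valuation ring
$$\mathcal O=\{z\in L:\ |z|\le\delta^{-m}\text{ for some }m\ge1\}.$$
Its maximal ideal is $\mathfrak p=\{z:|z|<\delta^m\text{ for all }m\}$. It contains $k$ and $b(A)$, because $A=A^\circ[1/\varpi]$.

Let $L_1$ be a maximal subfield of $\mathcal O$ containing $k$. It is algebraically closed, since $\mathcal O$ is integrally closed in $L$. It maps onto $\mathcal O/\mathfrak p$, since a lift of a transcendental residue could be adjoined to it. Hence there is a $k$-homomorphism $b_1\colon A\to L_1\subset L$ with $b_1\equiv b\pmod{\mathfrak p}$.

For $0<t\le1$ we have $|\operatorname{disc}_YF_b|_{c,t}>\delta$. By Lemma 2.1, $N(F_{b_1},c,t)=N(F_b,c,t)$ for these $t$. So $\beta$ is also a jump of $F_{b_1}$.

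The jumps of $F_{b_1}$ form a finite definable set of balls, and the algebraic closure of $\operatorname{Frac}b_1(A)$ is an elementary submodel of $L$. Thus $\beta$ contains an element $c_1\in L_1$ algebraic over $\operatorname{Frac}b_1(A)$. Choose $q\in A[T]$ with $q_{b_1}\ne0$ and $q_{b_1}(c_1)=0$.

The nonzero Taylor coefficients of $q_{b_1}$ at $c_1$ lie in $L_1^\times\subset\mathcal O^\times$, and $r\ge\delta^2$. So we can choose $m>\deg q$ with $|q_{b_1}|_{c,r}>\delta^m$. Put
$$Q=q+(\varpi\omega)^m .$$
Then $\varpi^{-m}Q$ is monic, and
$$|Q_b-q_{b_1}|_{c,r}\le\delta^m<|q_{b_1}|_{c,r}.$$
By the Newton polygon, $Q_b$ and $q_{b_1}$ have the same number of roots in $\beta$. In particular $Q_b$ has one.

(b) For fixed $(P,s)$ the property is a sentence, by Lemma 2.2. We only consider $P$ with $P(0)=0$. The property then persists when $s$ is increased or $P$ is replaced by a multiple. By compactness it suffices to find $(P,s)$ in each model.

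Let $L_0$ be the algebraic closure of $\operatorname{Frac}b(A)$ in $L$. Apply universal separation to each irreducible factor of $F_b$ and each coordinate $T-c$ with $Q_b(c)=0$. Taking numerators, denominators and the factors of $F_b$ gives a finite separating subset of $L_0[T,Y]$. After scaling, all its coefficients are integral over $b(A)$, so they are roots of a single $P_b$. ∎

## 3. Proof of Theorem B

Let $X$ be affinoid. A fibre $E$ of $|f|$ is an affinoid space: it is a Laurent domain in the closed subspace cut out by the $f_i$ that vanish on $E$.

**Lemma 3.1.** *Let $\rho\colon X\to\Upsilon$ be a continuous retraction preserving $|f|$, with $E\cap\Upsilon$ finite. Suppose $\max_E|u|=\max_{E\cap\Upsilon}|u|$ for all $u\in\mathcal O(X)$. Then $|u(x)|\le|u(\rho x)|$ for all $x\in E$ and $u\in\mathcal O(E)$.*

*Proof.* Quotients of elements of $\mathcal O(X)$ by monomials in the $f_i$ not vanishing on $E$ are dense in $\mathcal O(E)$. These monomials have constant absolute value on $E$, so the hypothesis extends to $u\in\mathcal O(E)$. The set $\rho^{-1}(\rho x)$ is open and closed in $E$. Multiply $u$ by its idempotent. ∎

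A *normal cover* of $\mathbf D^n$ is a morphism $\pi\colon X=\mathcal M(R)\to\mathbf D^n$, where $R$ is the integral closure of $A_n$ in a finite normal extension $K$ of $\operatorname{Frac}A_n$. It is finite, since $A_n$ is Japanese. The automorphism group $G$ of the extension acts transitively on geometric fibres. Hence $\pi$ is the topological quotient by $G$, and remains so after any affinoid base change.

**Proposition 3.2.** *Let $X$ be a normal cover of $\mathbf D^n$ and $f$ a finite list in $R$. There are a list $\mathbf Q=(Q_1,\dots,Q_n)$ in $A_n$ and a $G$-equivariant homotopy satisfying (R1)–(R4) for $(f,\mathbf Q)$. Moreover, $G$ acts semialgebraically on $\Upsilon$, and $|\mathbf Q|$ is finite-to-one on $\Upsilon$.*

*Proof.* We use induction on $n$. For $n=0$, $X$ is a point. Let $n>0$.

**Step 1: reduction to a polynomial equation.** Let $K_s$ be the maximal separable subextension of $K$. Choose a primitive element $y$ of $K_s$ with minimal polynomial $F_0\in A_n^\circ[Y]$. Its degree is $e=|G|$ and its discriminant $\Delta$ is nonzero.

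After an automorphism of $A_n$, we may assume that $\Delta$ and all nonzero coefficients of the minimal polynomials of the $f_i$ are distinguished in $T=T_n$. Put $A=A_{n-1}$ and $B=\mathbf D^{n-1}$. Each of these elements is a Weierstrass polynomial times a unit, and units have constant absolute value on $\mathbf D^n$. Let $\omega\in A^\circ[T]$ be the product of $T$ and all these Weierstrass polynomials. For small enough $\varpi\in k^\times$, we have $|\Delta|>|\varpi\omega|$ wherever $\omega\ne0$.

Divide each coefficient of $F_0$ by $\omega^2$, and truncate the quotient to a polynomial in $T$ with error at most $|\varpi|^2$. This gives a monic $F\in A^\circ[T][Y]$ such that the coefficients of $F-F_0$ are bounded pointwise by $|\varpi\omega|^2$. By Lemma 2.1, $F$ satisfies (2.1).

The ring $R[1/\Delta]$ is radicial over $A_n[1/\Delta][y]$. So Lemma 2.1 also gives the following, after any base change:

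$(\dagger)$ If $\omega(x)\ne0$, the number of points over $x$ is the number of irreducible factors of $F$ over $\mathcal H(x)$.

Take $Q$, $P$ and $s$ from Proposition 2.3.

**Step 2: the vertical homotopy.** We use Berkovich's homotopy [B90, §6.1]. For $x\in\mathbf D^n$ and $t\in[0,1]$, define $x_t$ by
$$|u(x_t)|=\max_{\nu\ge0}|\partial_\nu u(x)|\,t^\nu\qquad(u\in A[T]),\tag{3.1}$$
where the $\partial_\nu$ are the Hasse derivatives in $T$. The point $x_t$ is continuous in $(x,t)$. If $(b,c)$ is a geometric point over $x$, then $x_t$ is the image of the Gauss point $\eta_{c,t}$ in the fibre over $b$.

Let $\tau(x)$ be the distance from $c$ to the nearest root of $Q_b$. Since $Q(0)=0$, we have $\tau\le1$. Where $Q\neq 0$,
$$\tau=\min_{\nu\ge1}|Q/\partial_\nu Q|^{1/\nu}.$$
Since $Q$ is monic, also $\tau\le|Q|^{1/\deg Q}$. Hence $\tau$ is continuous everywhere. The description by balls gives $(x_t)_{t'}=x_{\max(t,t')}$ and $\tau(x_t)=\max(t,\tau(x))$.

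It follows that $V_t(x)=x_{t\tau(x)}$ satisfies (R1). Its final image $\Sigma$ consists of the images of the points $\eta_{a,r}$ with $Q_b(a)=0$, $|a|\le1$ and $0\le r\le1$. It preserves the projection to $B$ and the absolute value of every monic factor of $Q$.

We claim that its tracks are admissible for $\pi$. Suppose $\tau(x)>0$. Let $z\in\pi^{-1}(x)$, and let $\bar z$ be a geometric point over $z$, with image $(b,c)$. The path $t\mapsto\eta_{c,t}$, for $0\le t\le\tau(x)$, is admissible for the $G$-action on the geometric fibre $X_b$. Indeed, at $t=0$ the number of preimages has its maximal value $e$. For $0<t<\tau(x)$, the ball $D(c,t)$ contains no root of $Q_b$, so it is not a jump, and we apply $(\dagger)$.

Lift this path from $\bar z$, and let $z_t\in X$ be the image of the lift at time $t$. Any two choices of $\bar z$ agree over a common extension, so $z_t$ depends only on $z$, by uniqueness of lifts. The map $z\mapsto z_t$ from $\pi^{-1}(x)$ to $\pi^{-1}(x_t)$ is $G$-equivariant, hence surjective. Thus $N_\pi(x_t)\le N_\pi(x)$. Applying this at every point of the track proves the claim.

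By Lemma 1.1, $V$ lifts to an equivariant homotopy of $X$ satisfying (R1), with final image $\pi^{-1}(\Sigma)$.

**Step 3: a splitting cover of the base.** Choose a normal cover $B'=\mathcal M(A')$ of $B$, with group $G'$, such that:

- $P$ and $Q$ split over $A'$, and we write $a_1,\dots,a_q$ for the distinct roots of $Q$;
- each $F(a_i,Y)$ splits over $A'$;
- for each root $a_i$ of $\omega$, there is an $A$-algebra map $\psi_i\colon R/\omega R\to A'$ sending $T$ to $a_i$.

The last condition can be met because $R/\omega R$ is finite over $A_n/(\omega)=A[T]/(\omega)$ and the map on spectra is surjective.

The group $G\times G'$ acts on $X'=X\times_BB'$. We have $X'/G'=X$, and $\pi'\colon X'\to B'\times\mathbf D^1$ is the quotient by $G$.

Let $\Sigma'\subset B'\times\mathbf D^1$ be the preimage of $\Sigma$. It consists of the Gauss points $\eta(b,i,r)$ with centre $a_i(b)$ and radius $r$ over $b\in B'$, where $|a_i(b)|\le1$ and $0\le r\le1$.

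*Claim. There is a finite list $g$ in $A'$ such that, for each $i$, the number $N_{\pi'}(\eta(b,i,r))$ is a semialgebraic function of $(|g(b)|,r)$.*

Suppose $r>0$, and let $\bar b$ be a geometric point over $b$. By Proposition 2.3(b), polynomials over $A'$ separate $\mathcal V(F_{\bar b},a_i(\bar b),r)$. So these valuations stay distinct on $\mathcal H(b)[T,Y]/(F)$. By $(\dagger)$, the number in question is therefore $N(F_{\bar b},a_i(\bar b),r)$. Lemma 2.2 and quantifier elimination express it by inequalities between monomials in $r$ and absolute values of elements of $A'$.

Suppose $r=0$. If $\omega$ does not vanish at the point, the number is $e$, by $(\dagger)$. Otherwise $a_i(b)=a_j(b)$ for a root $a_j$ of $\omega$. The fibre is then the $G$-orbit of the $\mathcal H(b)$-rational point defined by $\psi_j$. Its cardinality is determined by which of the functions $\psi_j(\gamma y_l-y_l)$ vanish at $b$, where $\gamma\in G$ and the $y_l$ generate $R$ over $A_n$. This proves the claim.

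**Step 4: the horizontal homotopy.** Include all $a_i$ and $a_i-a_j$ in $g$. Apply the induction hypothesis to $(B',g)$. We obtain $Q_1,\dots,Q_{n-1}\in A$ and a homotopy $h$ with final image $\Upsilon_{B'}$. Put $Q_n=Q$.

Consider the map
$$\lambda\colon\Sigma'\to B'\times\mathbf R^q,\qquad x\mapsto\big(b,|T-a_1|(x),\dots,|T-a_q|(x)\big).$$
At $\eta(b,i,r)$ its $j$-th real coordinate is $\max(r,|a_i-a_j|(b))$. The least coordinate is $r$, and any index attaining it gives a centre. So $\lambda$ is injective, and it is an embedding by compactness.

Since $h$ preserves $|g|$, the homotopy $h_t\times\mathrm{id}$ preserves $\lambda(\Sigma')$. It therefore defines a continuous $G'$-equivariant homotopy
$$\eta(b,i,r)\longmapsto\eta(h_tb,i,r)$$
of $\Sigma'$ satisfying (R1). By Step 3, $N_{\pi'}$ is constant on its tracks.

Lemma 1.1 lifts it to $\pi'^{-1}(\Sigma')$, and the lift is $G\times G'$-equivariant by uniqueness. It descends to $\pi^{-1}(\Sigma)$. Let $H$ be the homotopy of Step 2 followed by this one. Then $H$ is $G$-equivariant and satisfies (R1).

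**Step 5: the remaining properties.** Both stages preserve $|\mathbf Q|$ and the absolute values of the monic factors of $Q$. So they preserve the absolute values of the coefficients of the minimal polynomial of each $f_i$. By the Newton polygon, these determine $|f_i|$ up to finitely many possibilities, in a semialgebraic way. By continuity, $|f_i|$ is constant on tracks. This proves (R2).

The set $\Theta=\lambda(\Sigma')\cap(\Upsilon_{B'}\times\mathbf R^q)$ is compact and semialgebraic, and $N_{\pi'}$ is semialgebraic on it. By Lemma 1.2(2), its preimage $\Upsilon'\subset X'$ is semialgebraic. By Lemma 1.2(1), so are $|f|$, $|\mathbf Q|$ and the action of $G\times G'$ on $\Upsilon'$. These structures descend to $\Upsilon=\Upsilon'/G'$.

The value of $|Q|$ at $\eta(b,i,r)$ is strictly increasing in $r$. With the induction hypothesis, this shows that $|\mathbf Q|$ is finite-to-one on $\Upsilon$. Hence $\dim\Upsilon\le n$, and (R3) holds.

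For $u\in A[T]$, the first stage does not decrease $|u|$, by (3.1). At $\eta(b,i,r)$ we have $|u|=\max_\nu|(\partial_\nu u)(a_i)(b)|\,r^\nu$. So (R4) for $h$ gives $|u|\le|u|\circ\rho$. By density this holds for all $u\in A_n$.

For $u\in R$ with minimal polynomial $Y^m+c_1Y^{m-1}+\dots+c_m$, we have
$$\max_{\gamma\in G}|u(\gamma x)|=\max_l|c_l(x)|^{1/l}.$$
Hence $|u(x)|\le\max_\gamma|u(\gamma\rho x)|$. Lemma 3.1, applied to the $G$-invariant list $\mathbf Q$, gives (R4). ∎

*Proof of Theorem B.* Choose a finite morphism $X\to\mathbf D^n$ with $n=\dim X$. Then $X$ is a closed subspace of
$$X_1=\mathcal M\big(A_n[Y_1,\dots,Y_s]/(P_1(Y_1),\dots,P_s(Y_s))\big)$$
for some monic polynomials $P_l$. Lift $f$ to $X_1$ and add equations of $X$ to the list. It then suffices to treat $X_1$.

Let $Z$ be a normal cover of $\mathbf D^n$, with group $G$, that splits all $P_l$. Let $J$ be the finite set of $\mathbf D^n$-morphisms $\iota\colon Z\to X_1$. The map $J\times Z\to X_1$ is surjective. By transitivity on geometric fibres, $\iota z=\iota'z'$ if and only if there is $\gamma\in G$ such that $z'=\gamma z$ and all functions $\iota^*Y_l-(\iota'\gamma)^*Y_l$ vanish at $z$.

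Apply Proposition 3.2 to $Z$, with all these differences and all $\iota^*f_i$. The homotopy respects the above equivalence relation, so it descends to $X_1$. On $J\times\Upsilon_Z$ the relation is closed and semialgebraic. Properties (R1)–(R4) for the list $(f,\mathbf Q)$ pass to the quotient. ∎

A subset of an affinoid space is *semianalytic* if it is a finite Boolean combination of sets $\{|u|\le\lambda|v|\}$ with $\lambda>0$. Compact strictly analytic domains in a strictly affinoid space are semianalytic, by the Gerritzen–Grauert theorem.

**Corollary 3.3.** *A semianalytic subset $C$ of a strictly affinoid space has a basis of contractible open sets. If $C$ is closed and $k$ has a countable dense subset, then $C$ is a compact metrizable ANR.*

*Proof.* Let $U$ be a neighbourhood of $x$ in $C$. Choose a list $f$, including functions that define $C$, and an open set $O\subset\mathbf R^m$ with $x\in C\cap|f|^{-1}(O)\subset U$. Apply Theorem B. The point $\rho(x)$ has a contractible open neighbourhood $O'$ in $C\cap\Upsilon$ contained in $|f|^{-1}(O)$. By (R1) and (R2), $\rho^{-1}(O')$ is open in $C$, lies in $U$, and deformation retracts onto $O'$.

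Under the further hypotheses, $C$ is compact and metrizable. Given $\varepsilon>0$, choose $f$ so that the fibres of $|f|$ on $C$ have diameter $<\varepsilon$. Then $\mathrm{id}_C$ is $\varepsilon$-homotopic to a map factoring through the polyhedron $C\cap\Upsilon$. By Hanner's criterion [H], a compact metric space with this property for every $\varepsilon$ is an ANR. ∎

## 4. Affinoid polydisc bundles and Theorem A

The following is an analytic version of the device of Jouanolou and Thomason [J], [Wb]. Sections of line bundles on a special fibre need not lift to the formal model. We therefore impose Jouanolou's equation only modulo a small element $\varpi$.

**Proposition 4.1.** *Let $X$ be a compact $k$-analytic space, with $k$ arbitrary. There exist a strictly affinoid space $W$ over a nontrivially valued extension of $k$, a continuous map $p\colon W\to X$, a continuous section $\sigma$ of $p$, and a homotopy $\Phi$ from $\mathrm{id}_W$ to $\sigma p$ with $p\Phi_t=p$.*

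*If $k$ is nontrivially valued and $X$ is strict, then $p$ can be taken to be a morphism of strictly $k$-analytic spaces.*

*Proof.* On the product of $X$ with the closed polydisc of polyradius $r$, define $\Phi$ over affinoid domains of $X$ by
$$|u(\Phi_tw)|=\max_\nu|\partial_\nu u(w)|\,(tr)^\nu .\tag{4.1}$$
It sends a geometric point to the maximal point of the polydisc of polyradius $tr$ around it in its fibre. At $t=1$ it is the projection followed by the Gauss section.

This homotopy preserves the subset where the coordinates have absolute values $r_i$. For suitable $r$, that subset is $X_r=X\hat\otimes_kk_r$, where $k_r$ is a nontrivially valued field and $X_r$ is strictly $k_r$-analytic. The data $(p,\sigma,\Phi)$ can be composed. So we may assume that $k$ is nontrivially valued and $X$ is strict.

Then $X$ has a quasi-compact admissible formal model $\mathfrak Y$ ([B93, 1.6.1], [BL]). Fix $\varpi\in k$ with $0<|\varpi|<1$. A subscript $0$ denotes reduction modulo $\varpi$.

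*A suitable model.* Cover $\mathfrak Y$ by finitely many affine opens $\mathfrak U_j$. Choose finitely generated ideal sheaves $\mathfrak a_j$ containing $\varpi$, with zero loci $\mathfrak Y\setminus\mathfrak U_j$. Let $\mathfrak X$ be the admissible blow-up of $\mathfrak a=\prod\mathfrak a_j$.

Each $\mathfrak a_j\mathcal O_{\mathfrak X}$ is invertible. Its inverse has a canonical section $m_j$, whose non-vanishing locus $U_j\subset\mathfrak X_0$ is the preimage of $\mathfrak U_j$. The line bundle $\mathfrak a\mathcal O_{\mathfrak X}$ is ample on $U_j$. So $U_j$ is covered by affine non-vanishing loci of sections $s$ of its powers.

For large $l$, the section $s\,m_j^l$ extends to the quasi-compact quasi-separated scheme $\mathfrak X_0$. After one more multiplication by $m_j$, the extension has the same non-vanishing locus as $s$. We obtain line bundles $\mathcal L_1,\dots,\mathcal L_N$ on $\mathfrak X$ and sections $s_i\in\Gamma(\mathfrak X_0,\mathcal L_i)$ whose non-vanishing loci are affine and cover $\mathfrak X_0$.

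*The bundle.* Let $\mathfrak V$ be the formal total space of $\bigoplus\mathcal L_i^{-1}$, with tautological sections $t_i$. Let $J\subset\mathfrak V_0$ be the closed subscheme $\sum s_it_i=1$. The functions $s_it_i$ on $J$ sum to $1$ and have affine non-vanishing loci. Hence $J$ is affine.

Locally on $\mathfrak X$, lift $s_i$ to $\tilde s_i$, and adjoin a variable $z$ to $\mathfrak V$ subject to
$$\sum\tilde s_it_i-1=\varpi z .$$
Replacing $\tilde s_i$ by $\tilde s_i+\varpi e_i$ corresponds to replacing $z$ by $z+\sum e_it_i$. The $e_i$ are unique by flatness, so these local schemes glue to a formal scheme $\mathfrak W$.

Since the $s_i$ have no common zero, $\mathfrak W\to\mathfrak X$ is locally a formal affine $N$-space, with affine-linear transition maps. Moreover, $\mathfrak W_0\to J$ is an affine-line bundle. Thus $\mathfrak W_0$ is affine, and so is $\mathfrak W$.

Its generic fibre $W$ is therefore strictly affinoid. Over a finite affinoid cover of $X$, it is a product with $\mathbf D^N$. The transition maps are affine isometries on geometric fibres, so the homotopies (4.1) and the Gauss sections glue. ∎

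*Proof of Theorem A.* Part (3) follows from Corollary 3.3.

For (1), every point has a compact analytic neighbourhood, so we may assume $X$ compact. Let $U$ be a neighbourhood of $x$. Choose a contractible open set $O$ with $\sigma(x)\in O\subset p^{-1}(U)$. The inclusion $\sigma^{-1}(O)\to U$ factors through $O$, so it is null-homotopic.

For (2), apply Theorem B to $W$ and $p^*f$. For any $Z\subset\mathbf R^m$, the subset $|f|^{-1}(Z)$ of $X$ is homotopy equivalent to $\Upsilon\cap|p^*f|^{-1}(Z)$. Triangulation and Hardt triviality finish the proof. ∎

## 5. Proof of Theorem C

Cover $X$ by finitely many strictly affinoid domains $X_i$. For nonempty $I$, the intersection $X_I=\bigcap_{i\in I}X_i$ is affinoid.

Apply Theorem B to the $X_I$ in order of increasing $|I|$, obtaining $f^I$, $H^I$, $\rho_I$ and $\Upsilon_I$. We require that $f^I$ contain the restrictions of all $f^{I'}$ with $I'\subsetneq I$, and functions defining every $X_I\cap X_j$.

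*Claim. If $I\subset J$, then $\Upsilon_I\cap X_J\subset\Upsilon_J$, and the inclusion is semialgebraic.*

For $x\in X_J$, the path $\rho_IH^J_t(x)$ stays in a finite fibre of $|f^I|$ on $\Upsilon_I$. So $\rho_I\rho_J=\rho_I$ on $X_J$. For $y\in\Upsilon_I\cap X_J$ and $u\in\mathcal O(X_I)$, property (R4) gives
$$|u(y)|\le|u(\rho_Jy)|\le|u(\rho_I\rho_Jy)|=|u(y)|.$$
Hence $\rho_Jy=y$.

The map $\rho_I\colon\Upsilon_J\to\Upsilon_I$ preserves $|f^I|$, so it is semialgebraic by Lemma 1.2(1). The fibre of $|f^I|$ through $y$ lies in $X_J$. So for $u$ in the list $f^J$, Lemma 3.1 gives
$$|u(y)|=\max\{|u(y')|:\ y'\in\Upsilon_J,\ \rho_Iy'=y\}.$$
Thus $|f^J|$ is semialgebraic on $\Upsilon_I\cap X_J$. A second use of Lemma 1.2(1) proves the claim.

By the claim, $S=\bigcup_I\Upsilon_I$ is the quotient of $\coprod\Upsilon_I$ by a closed semialgebraic equivalence relation. So $S$ is a polyhedron of dimension $\le\dim X$.

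Take $W$ from Proposition 4.1, and apply Theorem B to it with functions defining the $p^{-1}(X_i)$. Put $\theta=\rho_W\sigma$. For every union $Z$ of sets $X_I$, the map $\theta$ is a homotopy equivalence from $Z$ to $Z^\flat=\Upsilon_W\cap p^{-1}(Z)$.

Enumerate the index sets $I_1,I_2,\dots$ by non-increasing cardinality. Put
$$Z_m=\bigcup_{l\le m}X_{I_l},\qquad S_m=\bigcup_{l\le m}\Upsilon_{I_l}.$$
Let $I=I_m$. For $l<m$, the set $I\cup I_l$ precedes $I$. So the claim gives $S_{m-1}\cap\Upsilon_I=Z_{m-1}\cap\Upsilon_I$, which is a deformation retract of $Z_{m-1}\cap X_I$.

By induction on $m$, the map
$$\theta\colon S_{m-1}\cup\Upsilon_I\to Z_{m-1}^\flat\cup X_I^\flat$$
is a homotopy equivalence on both pieces and on their intersection. By the gluing lemma for polyhedra, it is a homotopy equivalence $S_m\to Z_m^\flat$. It follows that $S\hookrightarrow X$ is a homotopy equivalence.

A homotopy inverse $X\to S$ restricts to a map homotopic to $\mathrm{id}_S$. By Borsuk's homotopy extension theorem, which applies to maps from compact Hausdorff pairs into polyhedra, this inverse is homotopic to a retraction. ∎

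## 6. Images of morphisms

We use three facts about compact metrizable ANRs.

- If $E\subset C$ and $S$ are ANRs, then so is any adjunction space $C\cup_ES$ [Bo, Ch. V].
- Retracts of ANRs are ANRs, and ANRs are locally contractible [Bo].
- A compact ANR has the homotopy type of a polyhedron [We].

Until the proof of Theorem D, $k$ is nontrivially valued and all spaces are compact, separated and strict.

A *decomposition* of $X$ is a finite sequence of *cells* $(p_i\colon W_i\to X,\ E_i\subset C_i)$. Here $W_i$ is strictly affinoid, and $E_i\subset C_i$ are closed semianalytic subsets of $W_i$. With $X^i=p_i(C_i\setminus E_i)$, we require:

1. every geometric point of $X$ lifts uniquely to $\coprod_i(C_i\setminus E_i)$;
2. $p_i(E_i)\subset\bigcup_{j<i}X^j$.

A subset $S\subset X$ is *cellular* if, for some decomposition and some set $I$ of indices,
$$S=\bigcup_{i\in I}X^i=\bigcup_{i\in I}p_i(C_i).$$
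Such an $S$ is built by successively attaching $C_i$ along $E_i$, for $i\in I$. By Corollary 3.3, it is an ANR when $k$ has a countable dense subset.

A finite strictly affinoid cover $(V_l)$ gives a decomposition, with $C_l=V_l$ and $E_l=V_l\cap\bigcup_{j<l}V_j$.

Let $Z\subset X$ be Zariski closed, and write $Z$ also for its preimages. A decomposition can be replaced by the cells $(E_i\cap Z\subset C_i\cap Z)$, followed by the cells $(E_i\cup(C_i\cap Z)\subset C_i)$. We call these the *inner* and *outer* cells for $Z$. In particular $Z$ is cellular.

Two decompositions have a product, ordered lexicographically. In $W_i\times_XW'_j$, take for $C$ the intersection of the preimages of $C_i$ and $C'_j$, and for $E$ the part of $C$ over $E_i$ or $E'_j$. So finite unions of cellular sets are cellular.

**Lemma 6.1.** *Let $q\colon Y\to X$ be a morphism and $S\subset Y$ cellular. Then $q(S)$ is cellular in each of the following cases:*

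*(a) $q$ is an isomorphism over the complement of a Zariski closed set $Z$, and $q(S)\cap Z$ is cellular;*

*(b) $q$ is quasi-étale.*

*Proof.* (a) Take the inner cells for $Z$ of a decomposition of $X$ adapted to $q(S)\cap Z$. Follow them by the outer cells for $q^{-1}(Z)$ of a decomposition of $Y$ adapted to $S$.

(b) Let $X_d$ be the set of points with at least $d$ geometric preimages. It is a compact strictly analytic domain by [D, Th. 5.3], and it is empty for large $d$. Fix a finite strictly affinoid cover $(V_l)$ of $X$. Fix a decomposition $(W_i,E_i\subset C_i)$ of $Y$ and an index set $I$ defining $S$.

For each $l$, each $d\ge0$ and each $i_1\le\dots\le i_d$, let $W$ be the part of
$$V_l\times_XW_{i_1}\times_X\dots\times_XW_{i_d}$$
where the $d$ images in $Y$ are geometrically distinct. It is affinoid, since the diagonal of $Y\times_XY$ is open and closed.

Let $C\subset W$ be the locus where each coordinate lies in its $C_{i_a}$. Let $E\subset C$ be the locus where some coordinate lies in its $E_{i_a}$, or where the image in $X$ lies in $X_{d+1}\cup\bigcup_{j<l}V_j$.

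Let $G\subset\mathfrak S_d$ be the stabilizer of $(i_1,\dots,i_d)$. The quotient $W/G$ is strictly affinoid over $V_l$, and $W\to W/G$ is finite [BGR, 6.3.3]. Finite morphisms preserve semianalytic sets, by quantifier elimination. So $(W/G,\ E/G\subset C/G)$ is a cell.

Order these cells by increasing $l$, then decreasing $d$, then increasing $\sum i_a$. A geometric point of $C\setminus E$ enumerates an entire geometric fibre of $q$, together with the unique lifts of its points. This gives condition 1. A point of $E$ maps to a point of $X$ whose cell has smaller $l$, or else larger $d$, or else smaller $\sum i_a$. This gives condition 2. The cells with some $i_a\in I$ exhibit $q(S)$ as cellular. ∎

**Proposition 6.2.** *The image of any morphism $f\colon Y\to X$ is cellular.*

*Proof.* We use induction on $\dim Y$, starting from the empty space. By taking finite unions, we may assume $Y$ irreducible. We may also assume $X$ and $Y$ reduced.

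Ducros's embellishment theorem [D, Th. 4.3] provides:

- a tower $Z=Z_m\to\dots\to Z_0=X$ of blow-ups and quasi-étale morphisms between compact strict spaces;
- a divisor $\Delta\subset Z$ containing the preimages of all the centres;
- a closed subspace $Y'\subset Z$ with image $f(Y)$ in $X$, of pure dimension $\le\dim Y$, in which $Y'\cap\Delta$ has empty interior.

We may assume all $Z_j$ separated. To arrange this, successively replace the source of each quasi-étale step by the disjoint union of a finite affinoid cover, and pull back everything above it. This preserves the image of $Y'$ and the inequality $\dim(Y'\cap\Delta)<\dim Y$.

We show by descending induction that the image $S_j$ of $Y'$ in $Z_j$ is cellular. The set $S_m$ is Zariski closed. For a quasi-étale step, apply Lemma 6.1(b). For a blow-up, the intersection of $S_j$ with the centre is the image of a closed subspace of $Y'\cap\Delta$. It is cellular by the induction on dimension, so Lemma 6.1(a) applies. ∎

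*Proof of Theorem D.* The Gauss section makes $f(Y)$ a retract of its preimage $f_r(Y_r)$ in $X_r$, and $k_r$ still has a countable dense subset. So we may assume that $k$ is nontrivially valued and everything is strict.

If $X$ is affinoid, replace $Y$ by the disjoint union of a finite affinoid cover. Then $f(Y)$ is cellular by Proposition 6.2, hence an ANR.

In general, cover $X$ by strictly affinoid domains $X_1,\dots,X_s$, and put $S_i=f(Y)\cap X_i$. Both $S_i$ and $S_i\cap\bigcup_{j<i}S_j$ are images of compact strict spaces in $X_i$, so they are ANRs. By the adjunction theorem and induction, $f(Y)=\bigcup S_i$ is an ANR. ∎
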